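\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem*{assum}{Assumption (A)}
\theoremstyle{remark}
\newtheorem*{remarks*}{Remarks}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Lip}{Lip}

\begin{document}
\title[Uniqueness for the Liouville Equation in $\R^n$]{Uniqueness for the Liouville Equation in $\R^n$\\ with Even Quasi-Concave Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

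\begin{abstract}
We classify the normal solutions of
$$(-\Delta)^{n/2}w=Ke^w\quad\text{in }\R^n$$
in all dimensions $n\geq1$, for every even quasi-concave $K\geq0$ in $L^p_\loc$ with $p>1$. Up to the translations that preserve $K$, all solutions are even, and there is exactly one for each value of $w(0)$. The function $K$ need not be smooth, bounded, positive or decaying, and it need not be symmetric in any hyperplane. This extends a one-dimensional theorem of Ahrend and Lenzmann. We also answer a question of theirs in the negative: arbitrarily many solutions can have the same total curvature.
\end{abstract}

\maketitle

\section{Introduction and Main Results}

This paper concerns the Liouville equation
\begin{equation}\label{eq:L}
(-\Delta)^{n/2}w=Ke^w\quad\text{in }\R^n,\qquad \Lambda:=\int_{\R^n}Ke^w\,dx<+\infty,
\end{equation}
in any dimension $n\geq1$. It says that the conformal metric $e^{2w/n}|dx|^2$ has $Q$-curvature $K/n$, and we call $\Lambda$ the total curvature. For $n\geq3$ the operator annihilates quadratic polynomials, so uniqueness is a question about \textbf{normal solutions}. These are the functions $w\in L^1_\loc(\R^n)$ with $Ke^w\in L^1(\R^n)$ and
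\begin{equation}\label{eq:normal}
w(x)=\frac1\gamma\int_{\R^n}\log\Big(\frac{1+|y|}{|x-y|}\Big)K(y)e^{w(y)}\,dy+\mathrm{const},\qquad \gamma:=\frac{(n-1)!}{2}\,|\mathbb S^n|.
\end{equation}
We put $\Lambda_*:=2n\gamma$, which equals $2\pi$ when $n=1$.

For constant $K>0$ the normal solutions are known explicitly \cite{CL,Lin,WX,Xu}. For variable $K$ and $n=1$, Ahrend and Lenzmann \cite{AL} proved that solutions are even and are determined by $w(0)$. They assume that $K$ is positive, symmetric-decreasing and $C^1$, with $\sqrt K+|x\partial_x\sqrt K|\leq C(1+|x|)^{-1/2-\delta}$, and they ask whether $\Lambda$ also determines the solution. Lanz and Lenzmann \cite{LL} extended the method to $(-\Delta)^s$ on the line with $\frac12<s<1$. Battaglia, Cozzi, Fern\'andez and Pistoia \cite{BCFP} constructed multiple solutions on the line for non-monotone $K$. For $n\geq3$ and the powers $K=|x|^\beta$, $\beta>-n$, Li, Li, Wei and Yang \cite{LLWY} recently proved that the radial normal solution is unique up to dilation. For second order equations on planar domains with two axes of symmetry, uniqueness given the maximum can be obtained from the maximum principle; see \cite{DGP}.

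We treat all dimensions under the following hypothesis.

\begin{assum}
The function $K:\R^n\to[0,\infty]$ has the following properties.
\begin{enumerate}
\item[(i)] $K(-x)=K(x)$, and the sets $A_\tau:=\{K>\tau\}$ are convex for all $\tau>0$.
\item[(ii)] $K\in L^p_\loc(\R^n)$ for some $1<p<\infty$, and $K$ is not zero almost everywhere.
\end{enumerate}
\end{assum}

Condition (i) holds for radially non-increasing functions, for even log-concave functions, and for non-increasing functions of a norm. In general the shape of $A_\tau$ may change with $\tau$. An open convex set that is invariant under $\mathbb Zb$ is invariant under $\R b$, so
$$E_K:=\{b\in\R^n: K(\cdot+b)=K\text{ a.e.}\}$$
is a linear subspace. It is trivial if, for instance, $K$ tends to zero at infinity, or if $K$ is radial and not constant.

\begin{thm}\label{thm:1}
Let $n\geq1$ and let $K$ satisfy Assumption {\rm\textbf{(A)}}.
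\begin{enumerate}
\item[(i)] \textbf{Regularity and Total Curvature:} Every normal solution is continuous and has $0<\Lambda\leq\Lambda_*$. Equality holds if and only if $K$ is constant a.e.
\item[(ii)] \textbf{Symmetry and Monotonicity:} For every normal solution $w$ there is $b\in E_K$ such that $w(\cdot+b)$ is even and non-increasing along rays from the origin.
\item[(iii)] \textbf{Existence:} For every $a\in\R$ there is an even normal solution $w_a$ with $w_a(0)=\max w_a=a$.
\end{enumerate}
\end{thm}

Our main result says that there are no other solutions.

\begin{thm}[\textbf{Uniqueness}]\label{thm:2}
Let $n\geq1$ and let $K$ satisfy Assumption {\rm\textbf{(A)}}. The normal solutions of \eqref{eq:L} are exactly the functions $w_a(\cdot-b)$ with $a\in\R$ and $b\in E_K$. In particular, if $E_K=\{0\}$, any two normal solutions satisfy
\begin{equation}\label{eq:CL}
\widetilde w(0)=w(0)\quad\Rightarrow\quad\widetilde w\equiv w.
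\end{equation}
\end{thm}

The parameter $a$ cannot be replaced by the total curvature.

\begin{thm}[\textbf{Non-Uniqueness for Given $\Lambda$}]\label{thm:3}
Let $n,m\geq1$ and let $I\subset(0,\Lambda_*)$ be compact. There is a finite sum $K=\sum_jc_je^{-t_j|x|^2}$ with $c_j,t_j>0$ such that every $\Lambda\in I$ is the total curvature of at least $m$ normal solutions.
\end{thm}

\begin{remarks*}
1) For $n=1$, every distributional solution of \eqref{eq:L} with $\int|w|(1+x^2)^{-1}dx<\infty$ is normal; see the proof of \cite[Lemma 2.3]{AL}. Thus Theorem \ref{thm:2} contains the uniqueness theorem of \cite{AL}. The functions in Theorem \ref{thm:3} satisfy the hypotheses of \cite{AL}, so the question raised there has a negative answer.

2) By uniqueness, $w_a$ inherits every orthogonal symmetry of $K$. For constant $K$ we recover the classical classification. For any norm and $0<\alpha<n$, the normal solution with $K=\|x\|^{-\alpha}$ is unique up to dilation. The positive powers treated in \cite{LLWY} are not covered.

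3) Implication \eqref{eq:CL} fails if one drops the evenness of $K$, or the convexity of its level sets, or (for $n\geq3$) normality; see Section \ref{sec:non}.
\end{remarks*}

\subsection*{Comments on the Uniqueness Proof}
The argument of \cite{AL} combines a one-dimensional monotonicity formula with continuation in $w(0)$. We use neither, and moving planes are unavailable because $K$ has no hyperplane of symmetry in general. Our proof has three parts, each based on writing the logarithmic kernel as a mixture of Gaussians.

First, we sample many points from the density $\rho=Ke^w$ and join them by random springs. Given the springs, the law of the points is close to an even log-concave measure, up to a common translation. This shows that a translate of $\rho$ is a limit of sums of even log-concave functions. Second, we deduce that the linearized operator is nonnegative on odd functions. Third, we prove a counterpart of the key lemma of \cite{AL}. If the difference $\psi$ of two even solutions vanishes at the origin but not identically, then one of the odd functions $x_j\psi/|x|^2$ violates this nonnegativity.

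Several ingredients have a history. The cone generated by symmetric convex sets is due to Sherman \cite{Sh}. Particle approximations of \eqref{eq:L} appear in \cite{Ki}. Gaussian mixtures with auxiliary random variables are used for gradient models in \cite{BK} and, in Poisson form, for the polaron in \cite{MV}. The coupling in Section \ref{sec:sym} is in the spirit of Funaki and Spohn \cite{FS}, and its estimate follows the proof of the HWI inequality \cite{OV}. The third part uses the conditional positivity of the thin plate spline kernel $|x|^2\log|x|$; see \cite{Mi}.

\section{Preliminaries}\label{sec:pre}

We write $B_R$ for the open ball about the origin and $\rho=Ke^w$. After changing $K$ on a null set, we may assume that the sets $A_\tau$ are open. Note that $K(sx)\geq K(x)$ for $0<s<1$.

\subsection{The Logarithmic Potential and Regularity}
For $f\in L^1\cap L^p_\loc$ we set
$$\G f(x):=\frac1\gamma\int_{\R^n}\log\frac{|y|}{|x-y|}\,f(y)\,dy .$$
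The kernel satisfies
\begin{equation}\label{eq:ker}
\Big|\log\frac{|y|}{|x-y|}\Big|\leq\log(1+|x|)+\log_+\frac1{|y|}+\log_+\frac1{|x-y|}.
\end{equation}
It is $O(|x|/|y|)$ for $|y|\geq2|x|$, and it is continuous in $x$ with values in $L^{p'}(B_R)$ for each $R$. H\"older's inequality and the Arzel\`a--Ascoli theorem therefore give the following.

\begin{lem}\label{lem:G}
The function $\G f$ is continuous. If $(f_k)$ is bounded in $L^1$ and in $L^p_\loc$, then $(\G f_k)$ is precompact for locally uniform convergence. If also $f_k\to f$ in $L^p_\loc$, then $\G f_k\to\G f$.
\end{lem}

\begin{lem}\label{lem:reg}
Every normal solution is continuous and satisfies $w=w(0)+\G\rho$.
\end{lem}

\begin{proof}
This is the argument of Brezis and Merle \cite{BM}. Fix $R$ and $q<\infty$. Put $f=\rho\one_{B_{2R}\cap\{\rho>M\}}$, with $M$ so large that $q\|f\|_1<n\gamma$. The contribution of $\rho-f$ to \eqref{eq:normal} is bounded on $B_R$. By Jensen's inequality, the exponential of the contribution of $f$ is in $L^q(B_R)$. Hence $e^w\in L^q_\loc$ for all $q<\infty$, and $\rho\in L^r_\loc$ for $1<r<p$. So $w-\G\rho$ is constant, and Lemma \ref{lem:G} applies with exponent $r$.
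\end{proof}

For $t>0$ and $0<\eps<1$ we define
$$g_t(x):=e^{-t|x|^2/2},\qquad W_\eps:=\frac1{2\gamma}\int_\eps^{1/\eps}g_t\,\frac{dt}t,\qquad \G_\eps f:=W_\eps*f-(W_\eps*f)(0).$$
Then
\begin{equation}\label{eq:gradW}
\nabla W_\eps(x)=-\frac{x}{\gamma|x|^2}\big(g_\eps(x)-g_{1/\eps}(x)\big).
\end{equation}
The last factor lies in $[0,1]$ and tends to $1$ as $\eps\to0$ for $x\neq0$. Hence $W_\eps(x)-W_\eps(y)$ tends to $\gamma^{-1}\log(|y|/|x|)$ and is dominated by the modulus of this limit. In particular, $\G_\eps f\to\G f$ pointwise and locally boundedly.

\subsection{A Pohozaev Inequality}

\begin{lem}\label{lem:poho}
Let $K$ satisfy {\rm\textbf{(A)}} and be bounded, and let $w$ be a normal solution. For $\zeta\in C^1_c(B_r)$ with $0\leq\zeta\leq1$,
\begin{equation}\label{eq:poho}
n\Lambda\Big(1-\frac\Lambda{\Lambda_*}\Big)\geq\big(\inf_{B_r}e^w\big)\int K\Div(x\zeta)\,dx\geq0 .
\end{equation}
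If $K$ is constant, then $\Lambda=\Lambda_*$.
\end{lem}

\begin{proof}
By \eqref{eq:gradW} and Lemma \ref{lem:grad}, $\nabla W_\eps*\rho$ is bounded in $L^2_\loc$. So $w\in H^1_\loc$, and $\nabla w$ is the weak limit of these functions. Take $0\leq\chi_0\in C_c^\infty$ with $\chi_0=1$ on $B_1$. For $R\geq r$ put $\chi=\chi_0(\cdot/R)$ and $F(x)=x\chi(x)$. For $0<s<1$,
\begin{align*}
s^{-n}\int\chi(x/s)\rho(x)\,dx-\int\chi(x)K(x)e^{w(sx)}dx
&=\int\chi(x)\big(K(sx)-K(x)\big)e^{w(sx)}dx\\
&\geq\big(\inf_{B_r}e^w\big)\int\zeta(x)\big(K(sx)-K(x)\big)dx\geq0.
\end{align*}
Equality holds throughout if $K$ is constant. Divide by $1-s$ and let $s\to1$. The last integral gives $\int K\Div(x\zeta)$, and the left side gives
$$\int\rho\,(\Div F+F\cdot\nabla w)=\int\rho\Div F-\frac1{2\gamma}\iint\frac{(F(x)-F(y))\cdot(x-y)}{|x-y|^2}\rho(x)\rho(y)\,dx\,dy.$$
Here we symmetrized with $W_\eps$ in place of the logarithm and then let $\eps\to0$. Since $\Lip F$ does not depend on $R$, this expression tends to $n\Lambda-\Lambda^2/(2\gamma)$ as $R\to\infty$.
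\end{proof}

\subsection{Two Convex Cones}
For $\kappa\geq0$, call $u:\R^n\to[0,\infty)$ \emph{$\kappa$-log-concave} if $ue^{\kappa|x|^2/2}$ is log-concave. We use Pr\'ekopa's theorem \cite{Pr} that marginals of log-concave functions are log-concave. We also use the Brascamp--Lieb inequality \cite{BL} in the following form: for a $\kappa$-log-concave probability density with $\kappa>0$,
\begin{equation}\label{eq:BL}
|\Cov(h_1,h_2)|\leq\kappa^{-1}\Lip(h_1)\Lip(h_2).
\end{equation}

Let $\CC$ be the closed convex cone in $L^1_\loc(\R^n)$ generated by the even log-concave functions. It contains $K=\int_0^\infty\one_{A_\tau}d\tau$. Its continuous members are even and non-increasing along rays.

A pair $(u,hu)$ is \emph{elementary} if, for some $\kappa\geq0$, the function $u$ is even and $\kappa$-log-concave, and $h$ is odd with $\Lip h\leq\kappa$. Let $\PP$ be the closed convex cone in $L^1_\loc\times L^1_\loc$ generated by the elementary pairs. Then $u\in\CC$ if and only if $(u,0)\in\PP$, so (a) and (b) below contain the corresponding facts about $\CC$. By the Hahn--Banach theorem, both cones are stable under integration over a parameter.

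\begin{lem}\label{lem:cone}
Let $(u,f)\in\PP$.
\begin{enumerate}
\item[(a)] If $u,f$ are locally bounded, then $(u\tilde u,\,u\tilde f+\tilde uf)\in\PP$ for all $(\tilde u,\tilde f)\in\PP$, and $(e^u,e^uf)\in\PP$.
\item[(b)] If $u,f\in L^1$, then $(g_t*u,g_t*f)\in\PP$ for all $t>0$.
\item[(c)] If $u,f\in L^1$ and $\phi$ is bounded with $\Lip\phi\leq1$, then $|\int f\phi|\leq\int u$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) The indicated product of two elementary pairs is elementary, because the constants $\kappa$ add. Multiplication by a locally bounded pair is linear and continuous. So the product of an elementary pair with any member of $\PP$ lies in $\PP$. Thus multiplication by $(u,f)$ maps the elementary pairs, and hence all of $\PP$, into $\PP$. Summing the exponential series gives the second claim.

(b) By linearity, continuity and the limit $R\to\infty$, it suffices to treat an elementary pair multiplied by $\one_{B_R}$. This is again an elementary pair $(u,hu)$, and we may assume $\int u>0$. Put $\kappa'=t\kappa/(t+\kappa)$. The identity
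$$t|x-y|^2+\kappa|y|^2-\kappa'|x|^2=(t+\kappa)\Big|y-\frac{tx}{t+\kappa}\Big|^2$$
and Pr\'ekopa's theorem show that $g_t*u$ is $\kappa'$-log-concave. The function $h'=(g_t*(hu))/(g_t*u)$ is odd. For a unit vector $e$ we have $\partial_eh'(x)=t\Cov(h,e\cdot y)$, where the covariance refers to the $(t+\kappa)$-log-concave density proportional to $g_t(x-y)u(y)$. So $\Lip h'\leq\kappa'$ by \eqref{eq:BL}.

(c) For an elementary pair we have $\int_{B_R}hu=0$, and $h=0$ if $\kappa=0$. Hence \eqref{eq:BL} gives $|\int_{B_R}f\phi|\leq\int_{B_R}u$. This inequality extends to $\PP$, and we let $R\to\infty$.
\end{proof}

\begin{lem}\label{lem:exp}
Let $f\in L^1\cap L^p_\loc$ satisfy $g_t*f\in\CC$ for all $t>0$, as is the case if $f\in\CC$. Then $e^{\G f}$ and $e^{\G f-W_\eps*f}$ belong to $\CC$. In particular $\G f\leq0$.
\end{lem}

\begin{proof}
For $\delta<\eps$, both $e^{\G_\delta f}$ and $e^{\G_\delta f-W_\eps*f}$ are positive multiples of exponentials of bounded members of $\CC$. Let $\delta\to0$. Finally, $e^{\G f}$ is continuous and therefore maximal at the origin.
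\end{proof}

We call a normal solution \textbf{centered} if $e^w\in\CC$. In that case $\rho\in\CC$, and $w$ is even and non-increasing along rays.

\section{Even Symmetry}\label{sec:sym}

Item (ii) of Theorem \ref{thm:1} follows from the next result.

\begin{prop}\label{prop:sym}
For every normal solution $w$ there is $b\in E_K$ such that $w(\cdot+b)$ is centered.
\end{prop}

We need McCann's displacement convexity theorem \cite{Mc,Vi}. Let $(X,Y)$ be the optimal coupling, for the quadratic cost, of two bounded and compactly supported probability densities on a Euclidean space. Then $(1-s)X+sY$ has a density $\nu_s$, and $\int\nu_s\log\nu_s$ is convex in $s\in[0,1]$.

\begin{proof}
\textbf{Step 1: Truncation.} Put $v_\eps=w(0)+\G_\eps\rho$, $\sigma=\one_{B_R}Ke^{v_\eps}$ and $D_\tau=A_\tau\cap B_R$. The truncation error will be measured by
$$\mathcal E:=\int_0^\infty\diam(D_\tau)\int_{D_\tau}e^{v_\eps}\,|\nabla W_\eps*(\rho-\sigma)|\,dx\,d\tau .$$
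For fixed $R$ and $\eps\to0$ we have $v_\eps\to w$ boundedly on $B_R$, so $\sigma\to\rho\one_{B_R}$ in $L^p$. By Lemma \ref{lem:grad}, the contribution of $\rho\one_{B_R}-\sigma$ to $\mathcal E$ tends to zero. For the rest we use $\diam D_\tau\leq2R$ and \eqref{eq:gradW}, and obtain
$$\limsup_{\eps\to0}\mathcal E\leq\frac2\gamma R\,\eta(R),\qquad \eta(R):=\iint_{|x|<R\leq|y|}\frac{\rho(x)\rho(y)}{|x-y|}\,dx\,dy .$$
Since $|y|-|x|\leq|x-y|$, we have $\int_0^\infty\eta(R)\,dR\leq\Lambda^2$. Thus $\liminf_{R\to\infty}R\eta(R)=0$. We can therefore choose a sequence of triples $(R,\eps,N)$ with $R\to\infty$, $\eps\to0$ and integers $N\to\infty$, along which
\begin{equation}\label{eq:choice}
\|\sigma-\rho\|_1\to0,\qquad\mathcal E\to0,\qquad RN^{-1/2}\|\nabla W_\eps\|_\infty\to0 .
\end{equation}
Unspecified limits below are taken along this sequence. Set $M=\int\sigma$, so that $M\to\Lambda$.

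\medskip
\textbf{Step 2: Random springs.} Let $X_1,\dots,X_N$ be independent with density $\sigma/M$. Given $X=(X_i)$, choose the following objects independently: a number $\tau_i$, uniform in $(0,K(X_i))$, for each $i$; and a Poisson process $\Pi_{ij}$ on $[\eps,1/\eps]$ with intensity
$$\frac{M}{2\gamma(N-1)}\,g_t(X_i-X_j)\,\frac{dt}t$$
for each unordered pair $i\neq j$. Let $\omega$ be the collection of all $\tau_i$ and $\Pi_{ij}$. For $x\in(\R^n)^N$ define
$$Q(x)=\frac12\sum_{i<j}\sum_{t\in\Pi_{ij}}t\,|x_i-x_j|^2,\qquad H(x)=\sum_iv_\eps(x_i)-\frac M{N-1}\sum_{i<j}W_\eps(x_i-x_j).$$
The pair $(X_i,\tau_i)$ has density $M^{-1}e^{v_\eps(x_i)}\one_{D_{\tau_i}}(x_i)$. Relative to its law for $x_i=x_j$, the process $\Pi_{ij}$ has density
$$\exp\Big(-\frac M{N-1}\big(W_\eps(x_i-x_j)-W_\eps(0)\big)\Big)\prod_{t\in\Pi_{ij}}g_t(x_i-x_j).$$
By Bayes' formula, the law of $X$ given $\omega$ is
$$\mu_\omega\propto\one_\Omega\,e^{-Q+H},\qquad\Omega:=D_{\tau_1}\times\dots\times D_{\tau_N}.$$
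We compare it with the probability density $\pi_\omega\propto\one_\Omega e^{-Q}$, which is \emph{even and log-concave}. Given $\omega$, let $Y$ have law $\pi_\omega$ and be optimally coupled with $X$. This can be done measurably in $\omega$ by \cite[Corollary 5.22]{Vi}. Put $Z=X-Y$. We claim that
\begin{equation}\label{eq:energy}
\E\,Q(Z)=o(N).
\end{equation}

Fix $\omega$, write $\E_\omega$ for the conditional expectation, and let $\mathcal F(\nu)=\int\nu\log\nu+\int Q\nu$. Among probability densities on $\Omega$, the density $\pi_\omega$ minimizes $\mathcal F(\nu)$, and $\mu_\omega$ minimizes $\mathcal F(\nu)-\int H\nu$. The density $\nu_s$ of $X-sZ$ lives on the convex set $\Omega$. Since $Q$ is a quadratic form, McCann's theorem gives
\begin{align*}
\mathcal F(\mu_\omega)+\E_\omega[H(X-sZ)-H(X)]\leq\mathcal F(\nu_s)
&\leq(1-s)\mathcal F(\mu_\omega)+s\mathcal F(\pi_\omega)-s(1-s)\E_\omega Q(Z)\\
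&\leq\mathcal F(\mu_\omega)-s(1-s)\E_\omega Q(Z).
\end{align*}
Dividing by $s\to0$ and averaging over $\omega$, we get $\E Q(Z)\leq\E[\nabla H(X)\cdot Z]$. Now
$$\nabla_iH(X)=\nabla W_\eps*(\rho-\sigma)(X_i)+\frac1{N-1}\sum_{j\neq i}\Big(\nabla W_\eps*\sigma(X_i)-M\nabla W_\eps(X_i-X_j)\Big).$$
Given $X_i$, the terms of the sum are independent and have mean zero. Also $|Z_i|\leq\diam D_{\tau_i}\leq2R$. Hence
$$\frac1N\,\E Q(Z)\leq\frac{\mathcal E}M+\frac{2RM\|\nabla W_\eps\|_\infty}{\sqrt{N-1}},$$
and \eqref{eq:energy} follows from \eqref{eq:choice}.

\medskip
\textbf{Step 3: The displacement is almost a translation.} Let $z\in\R^n$ be a coordinatewise median of $Z_1,\dots,Z_N$, and let $J$ be an independent uniform index. We claim that
\begin{equation}\label{eq:rigid}
Z_J-z\to0\quad\text{in probability.}
\end{equation}
Fix $0<\delta<\frac12$ and choose $r$ with $\int_{|x|\geq r}\rho<\delta\Lambda/4$. Call $i$ good if $X_i\in B_r$. With probability tending to one, at most $\delta N/2$ indices are not good.

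Given $X$, let $I_1,I_2$ be disjoint sets, each of at least $\delta N/2$ good indices. Let $S$ be the total number of points in $[t_0,1]$ of the processes $\Pi_{ij}$ with $i\in I_1$ and $j\in I_2$. Once $\eps<t_0$, it is a Poisson variable with mean at least
$$\frac{\delta^2M}{8\gamma}\,e^{-2r^2}\log(1/t_0)\,N.$$
We fix $t_0>0$, independent of $N$, so that this eventually exceeds $10N$. Then $S\leq N$ has conditional probability at most $e^N\E[e^{-S}\mid X]\leq e^{-5N}$. There are at most $3^N$ pairs $(I_1,I_2)$. So with probability tending to one, $S>N$ for all of them simultaneously.

Assume that both of these likely events occur. Suppose that some fixed coordinate of $Z_i-z$ exceeds $\delta$ for more than $\delta N$ indices. Let $I_1$ consist of the good ones among them, and let $I_2$ consist of the good indices for which this coordinate is $\leq0$. Both sets have at least $\delta N/2$ elements, so $Q(Z)\geq\frac12t_0\delta^2N$. By \eqref{eq:energy}, the probability of this tends to zero. The same argument applies to $z-Z_i$. As $\delta$ is arbitrary, \eqref{eq:rigid} follows.

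\medskip
\textbf{Step 4: Locating the center.} As $s\to0$, the function $c\mapsto(g_s*\rho)(c/\sqrt s)$ converges to $\Lambda g_1$, uniformly together with its first two derivatives. We can therefore fix $s>0$ such that $q:=g_s*\rho$ has a unique maximum point $b$. For $t>0$ and $m\geq1$ put
$$\Psi(x;y_0,\dots,y_m)=\int_{\R^n}g_t(x+c-y_0)\prod_{l=1}^mg_s(c-y_l)\,dc .$$
This function is bounded, Lipschitz, and jointly even and log-concave. It is unchanged by a common translation of $y_0,\dots,y_m$.

Let $J_0,\dots,J_m$ be independent uniform indices. Given these indices and $\omega$, the expectation of $\Psi(x;Y_{J_0},\dots,Y_{J_m})$ is even and log-concave in $x$, by Pr\'ekopa's theorem. So the full expectation belongs to $\CC$. By \eqref{eq:rigid}, it differs by $o(1)$ from $\E\Psi(x;X_{J_0},\dots,X_{J_m})$. Passing to the limit, we find that
$$x\mapsto\int_{\R^n}(g_t*\rho)(x+c)\,q(c)^m\,dc\quad\text{belongs to }\CC.$$
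Since $q$ is continuous, integrable and vanishes at infinity, $q^m/\int q^m$ converges weakly to $\delta_b$ as $m\to\infty$. Thus $g_t*\rho_b\in\CC$ for all $t>0$, where $\rho_b=\rho(\cdot+b)$.

It follows that $\rho_b$ is even. As $w(\cdot+b)=w(b)+\G\rho_b$, Lemma \ref{lem:exp} gives $e^{w(\cdot+b)}\in\CC$. Hence $K=\rho e^{-w}$ is a.e.\ symmetric about $b$ as well as about $0$. So $2b\in E_K$, and therefore $b\in E_K$.
\end{proof}

\section{Compactness and Existence}

\begin{lem}\label{lem:comp}
Let $K_k$ and $K$ satisfy {\rm\textbf{(A)}}, with $K_k\to K$ in $L^p_\loc$. Let $v_k$ be continuous functions with $e^{v_k}\in\CC$ and $\Lambda_k:=\int K_ke^{v_k}\leq\Lambda_*$. Suppose that $v_k-\G(K_ke^{v_k})\to a\in\R$ locally uniformly. Then, along a subsequence, $v_k$ converges locally uniformly to a centered solution $w$ for $K$, with $w(0)=a$ and $\Lambda\leq\liminf\Lambda_k$.
\end{lem}

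\begin{proof}
We have $v_k\leq v_k(0)\to a$, so $K_ke^{v_k}$ is bounded in $L^1$ and in $L^p_\loc$. By Lemma \ref{lem:G}, a subsequence of $(v_k)$ converges locally uniformly to some $w$. Then $K_ke^{v_k}\to Ke^w$ in $L^p_\loc$. Fatou's lemma bounds $\Lambda$, and Lemma \ref{lem:G} gives $w=a+\G(Ke^w)$.
\end{proof}

The next result contains Theorem \ref{thm:1} (iii).

\begin{prop}\label{prop:ex}
For each $a\in\R$ there is a centered solution $w_a$ with $w_a(0)=a$. It has $\Lambda=\Lambda_*$ if $K$ is constant, and $\Lambda<\Lambda_*$ otherwise.
\end{prop}

\begin{proof}
Let $K_k=\min\{K,k\}\one_{B_k}$, which satisfies \textbf{(A)}. The set $\{f\in\CC:f\leq e^aK_k\}$ is nonempty, closed, bounded and convex in $L^2(B_k)$. By Lemmas \ref{lem:cone} and \ref{lem:exp}, it is preserved by the map $f\mapsto K_ke^{a+\G f}$. This map is continuous and compact by Lemma \ref{lem:G}. Schauder's theorem gives a fixed point $f_k$, and $a+\G f_k$ is a centered solution for $K_k$. Its total curvature $\Lambda_k$ is at most $\Lambda_*$ by Lemma \ref{lem:poho}, so Lemma \ref{lem:comp} yields $w_a$.

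If $K$ is constant, then $\Lambda=\Lambda_*$ by Lemma \ref{lem:poho}. Otherwise $K$ is not homogeneous of degree zero, since each nonempty $A_\tau$ is a neighborhood of the origin. Hence $\int K\Div(x\zeta)>0$ for some $\zeta\in C^1_c$ with $0\leq\zeta\leq1$. Then \eqref{eq:poho}, applied to $K_k$, keeps $\Lambda_k$ away from $\Lambda_*$ along the convergent subsequence.
\end{proof}

\section{Uniqueness}

\subsection{Stability in the Odd Sector}
For $f\in L^1$ let $\DD_\eps(f)=\int f\,(W_\eps*f)$. This quadratic form is nonnegative, because Gaussians are positive definite.

\begin{prop}\label{prop:stab}
Let $w$ be a centered solution. For all sufficiently small $\eps>0$,
\begin{equation}\label{eq:stab}
\DD_\eps(\rho\phi)\leq\int\rho\,\phi^2\quad\text{for all bounded odd $\phi$.}
\end{equation}
\end{prop}

\begin{proof}
By Lemma \ref{lem:split}, there are $r\geq2$ and a nonzero $\rho_1\in\CC$, vanishing outside $B_r$, with $\rho-\rho_1\in\CC$. Let $\eps<t_1:=1/(2r^2)$.

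The operator $\phi\mapsto W_\eps*(\rho\phi)$ is self-adjoint and Hilbert--Schmidt on the odd functions in $L^2(\rho\,dx)$. If \eqref{eq:stab} fails, it has an eigenvalue $\lambda>1$. The formula $\lambda\phi=W_\eps*(\rho\phi)$ extends an eigenfunction to a bounded, odd Lipschitz function on $\R^n$. We normalize it so that $\Lip\phi\leq1$.

By Lemmas \ref{lem:cone} and \ref{lem:exp}, $Ke^{w-W_\eps*\rho}\in\CC$. Exponentiating and then multiplying by this function, we obtain from Lemma \ref{lem:cone} (a) that, for bounded $h$,
\begin{equation}\label{eq:lift}
(W_\eps*\rho,h)\in\PP\quad\Rightarrow\quad(\rho,\rho h)\in\PP .
\end{equation}

To find a first such $h$, let $u$ be even and log-concave with $\int_{B_r}u>0$, and put $v=g_t*(u\one_{B_r})$ with $t\leq t_1$. The Hessian of $\log v$ equals $-t\,\mathrm{Id}$ plus $t^2$ times the covariance matrix of a probability measure on $B_r$. So $v$ is $\frac t2$-log-concave, and $(v,\frac t2\phi v)$ is elementary. By linearity and continuity,
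$$\big(g_t*\rho_1,\ \tfrac t2\,\phi\,(g_t*\rho_1)\big)\in\PP .$$
Integrate this against $dt/(2\gamma t)$ over $[\eps,t_1]$. The remaining part of $W_\eps*\rho$ belongs to $\CC$, and hence
$$(W_\eps*\rho,\theta\phi)\in\PP,\qquad\theta:=\frac1{4\gamma}\int_\eps^{t_1}g_t*\rho_1\,dt>0 .$$

Define $f_0=\rho\theta\phi$ and $f_{k+1}=\rho\,(W_\eps*f_k)$. By \eqref{eq:lift}, Lemma \ref{lem:cone} (b) and induction, $(\rho,f_k)\in\PP$ for all $k$. Lemma \ref{lem:cone} (c) now gives
$$\Lambda\geq\int f_k\phi=\lambda^k\int\rho\,\theta\,\phi^2 .$$
The last integral is positive, so this is false for large $k$.
\end{proof}

\subsection{Solutions Vanishing at the Origin}
Let $\mathcal L$ be the space of $f\in L^1(\R^n)$ with $\sup_x\|f\|_{L^p(x+B_1)}<\infty$.

\begin{lem}[Key Lemma]\label{lem:key}
Let $V\in\mathcal L$ be even and nonnegative, and suppose that \eqref{eq:stab} holds with $V$ in place of $\rho$ for all small $\eps$. Let $\psi$ be even and continuous, with $V\psi\in\mathcal L$ and $\psi=\psi(0)+\G(V\psi)$. If $\psi(0)=0$, then $\psi\equiv0$.
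\end{lem}

\begin{proof}
\textbf{Step 1.} We show that $\psi=O(|x|^2)$ at the origin. By evenness,
$$\psi(x)=\frac1{2\gamma}\int k(x,y)V(y)\psi(y)\,dy,\qquad k(x,y)=\log\frac{|y|^2}{|x-y||x+y|}.$$
We have $|k|\leq C|x|^2/|y|^2$ for $|y|\geq2|x|$. By scaling, $\|k(x,\cdot)\|_{L^{p'}(B_{2|x|})}=C|x|^\beta$ with $\beta=n/p'$. Suppose that $|\psi(y)|\leq C|y|^\alpha$ on $B_2$, which is true for $\alpha=0$. H\"older's inequality on $B_{2|x|}$ and on dyadic annuli gives, for $|x|\leq1$,
$$|\psi(x)|\leq C|x|^{\alpha+\beta}+C|x|^2\Big(1+\sum_{|x|\leq2^{-j}\leq1}2^{-j(\alpha+\beta-2)}\Big)\leq C|x|^{\min\{2,\,\alpha+\beta/2\}} .$$
After finitely many iterations we reach $\alpha=2$.

\medskip
\textbf{Step 2.} By \eqref{eq:ker}, $|\psi(x)|\leq C\log(2+|x|)$. So the odd functions $\phi_j=x_j\psi/|x|^2$ are bounded. The even function $m=V\psi/|x|^2$ satisfies
$$V\phi_j=x_jm,\qquad(1+|x|)|m|\leq CV,\qquad\int(1+|x|^2)|m|<\infty .$$
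These bounds and \eqref{eq:ker} make the two double integrals below absolutely convergent. We apply the hypothesis to $\phi_j$ and sum over $j$. Since $\int x_jm=0$, we may subtract from $W_\eps$ its value on the unit sphere before letting $\eps\to0$. This gives
$$-\iint x\cdot y\,\log|x-y|\;m(x)m(y)\leq\gamma\int m\psi=\iint|y|^2\log\frac{|y|}{|x-y|}\;m(x)m(y),$$
where the equality is $\psi=\G(V\psi)$. We symmetrize the right side and use $|x|^2+|y|^2-2x\cdot y=|x-y|^2$. With $\Phi(s)=s\log s$, the result is
\begin{equation}\label{eq:tps}
\iint T(x,y)\,m(x)m(y)\leq0,\qquad T(x,y):=\Phi(|x-y|^2)-\Phi(|x|^2)-\Phi(|y|^2).
\end{equation}

\medskip
\textbf{Step 3.} We have
$$\Phi(s)=\int_0^\infty\big(e^{-ts}-1+s(1-e^{-t})\big)\frac{dt}{t^2},$$
since both sides have second derivative $1/s$ and vanish at $s=0$ and $s=1$. Hence
$$T(x,y)=\int_0^\infty\Big(e^{-t|x-y|^2}-e^{-t|x|^2}-e^{-t|y|^2}+1-2(1-e^{-t})\,x\cdot y\Big)\frac{dt}{t^2}.$$
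Put $m_R=m\one_{B_R}$ and $\mu_R=m_R\,dx-(\int m_R)\delta_0$. As $m_R$ is even and compactly supported, Fubini's theorem gives
$$\iint T(x,y)\,m_R(x)m_R(y)=\int_0^\infty\iint e^{-t|x-y|^2}d\mu_R(x)\,d\mu_R(y)\,\frac{dt}{t^2}.$$
The inner double integral is nonnegative. For $|y|\leq|x|$, the mean value theorem gives $|\Phi(|x-y|^2)-\Phi(|x|^2)|\leq C|y|(1+|x|^2)$. Therefore $|T|\leq C(1+|x|^2)(1+|y|^2)$ everywhere. Let $R\to\infty$, using dominated convergence on the left and Fatou's lemma on the right. By \eqref{eq:tps}, the measure $\mu=m\,dx-(\int m)\delta_0$ satisfies $\iint e^{-t|x-y|^2}d\mu\,d\mu=0$ for almost every $t$. Thus $\widehat\mu=0$. Hence $m=0$ a.e., and $\psi=\G(V\psi)=0$.
\end{proof}

\subsection{Proof of Theorems \ref{thm:2} and \ref{thm:1} (i)}
By Propositions \ref{prop:sym} and \ref{prop:ex}, it suffices to show that two centered solutions with $w(0)=\widetilde w(0)=a$ coincide. The difference $\psi=w-\widetilde w$ is even and solves $\psi=\G(V\psi)$, where
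$$V:=K\int_0^1e^{sw+(1-s)\widetilde w}\,ds\leq\bar\rho:=\tfrac12(\rho+\widetilde\rho)\leq e^aK .$$
The function $x\mapsto|A_\tau\cap(x+B_1)|$ is even and log-concave, hence maximal at $0$. So $\|K\|_{L^p(x+B_1)}\leq\|K\|_{L^p(B_1)}$, and both $V$ and $V\psi=\rho-\widetilde\rho$ lie in $\mathcal L$.

Given a bounded odd $\phi$, put $\varphi=\phi V/\bar\rho$, with $\varphi=0$ where $K=0$. The convexity of $\DD_\eps$ and Proposition \ref{prop:stab} give, for small $\eps$,
$$\DD_\eps(V\phi)=\DD_\eps(\bar\rho\varphi)\leq\tfrac12\DD_\eps(\rho\varphi)+\tfrac12\DD_\eps(\widetilde\rho\varphi)\leq\int\bar\rho\,\varphi^2\leq\int V\phi^2 .$$
Lemma \ref{lem:key} yields $\psi\equiv0$, which proves Theorem \ref{thm:2}. Theorem \ref{thm:1} (i) now follows from Lemma \ref{lem:reg} and Proposition \ref{prop:ex}. \qed

\section{Non-Uniqueness}\label{sec:non}

\subsection{Proof of Theorem \ref{thm:3}}
Let $K$ be a finite sum of Gaussians as in the theorem, and let $\Lambda_K(a)$ be the total curvature of $w_a$. By Theorem \ref{thm:2}, the limit in Lemma \ref{lem:comp} is unique, so no subsequences are needed. Since $Ke^{w_a}\leq e^aK$, the function $\Lambda_K$ is continuous and tends to $0$ as $a\to-\infty$.

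For $K=g_1$, the function $w_a(e^{-a/n}x)-a$ is the centered solution for $g_1(e^{-a/n}x)$ that vanishes at the origin, and it has the same total curvature as $w_a$. These curvatures tend to $1$ as $a\to+\infty$. So Lemmas \ref{lem:comp} and \ref{lem:poho} give
\begin{equation}\label{eq:top}
\Lambda_{g_1}(a)\to\Lambda_*\quad\text{as }a\to+\infty.
\end{equation}

Now add a narrow spike to $K$. Put $K_\delta=K+\eta\,\delta^{-n}g_1(\cdot/\delta)$ with $\eta=|\log\delta|^{-2}$. We claim that for each $a\in\R$, as $\delta\to0$,
\begin{equation}\label{eq:glue}
\Lambda_{K_\delta}(a)\to\Lambda_K(a)\qquad\text{and}\qquad\Lambda_{K_\delta}(a-\log\eta)\to\Lambda_{g_1}(a).
\end{equation}

For the first limit, let $w$ be the solution for $K_\delta$ with $w(0)=a$. The function $f=(K_\delta-K)e^w$ has $\|f\|_1=O(\eta)$ and $\|f\|_\infty=O(\eta\delta^{-n})$. By \eqref{eq:ker}, $\G f=O(\eta|\log\delta|)\to0$ locally uniformly. Lemma \ref{lem:comp} with $K_k=K$ and dominated convergence give the claim.

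For the second limit, let $w(0)=a-\log\eta$ instead, and put $v(x)=w(\delta x)+\log\eta$. Then $v(0)=a$, and $v$ is the centered solution for $g_1+\eta^{-1}\delta^nK(\delta\,\cdot)$, which tends to $g_1$ uniformly. By Lemma \ref{lem:comp} and dominated convergence, $\int g_1e^v\to\Lambda_{g_1}(a)$. It remains to show that the second summand carries no curvature in the limit. By Lemma \ref{lem:exp} its potential is nonpositive, so $v\leq a+\G(g_1e^v)$. Fix $0<\beta<\min\{n,\Lambda_{g_1}(a)/\gamma\}$. From $g_1e^v\leq e^ag_1$ and
$$\log|x-y|\geq\log(1+|x|)-\log(1+|y|)-\log(1+|x-y|^{-1})$$
we get $v(x)\leq C-\beta\log(1+|x|)$ for small $\delta$. Therefore
$$\eta^{-1}\delta^n\int K(\delta x)e^{v(x)}dx\leq C\eta^{-1}\delta^\beta\int K(x)|x|^{-\beta}dx\to0,$$
which proves \eqref{eq:glue}.

Suppose that $a_1<\dots<a_{2k}$ are such that $\Lambda_K(a_j)<\min I$ for odd $j$ and $\Lambda_K(a_j)>\max I$ for even $j$. For $k=1$ this can be arranged with $K=g_1$, by \eqref{eq:top}. By \eqref{eq:glue} and $-\log\eta\to+\infty$, the function $K_\delta$ has $2k+2$ such points when $\delta$ is small. Induction up to $k=m$ and the intermediate value theorem finish the proof. \qed

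\subsection{The Hypotheses in \eqref{eq:CL}}
\emph{Evenness.} Let $K=g_1$ and $x_0\neq0$. The solutions $w_a$ are radially non-increasing. By \eqref{eq:poho} with $r=|x_0|$ and \eqref{eq:top}, we have $w_a(x_0)\to-\infty$ as $a\to+\infty$. The same holds as $a\to-\infty$, so the continuous map $a\mapsto w_a(x_0)$ is not injective. Thus \eqref{eq:CL} fails for the log-concave function $g_1(\cdot+x_0)$.

\emph{Convexity.} On the odd functions in $L^2(B_1)$, the operator $\G$ is compact, self-adjoint, nonnegative and nonzero. So there are $V=c\one_{B_1}$ with $c>0$ and a continuous odd $\psi\not\equiv0$ with $\psi=\G(V\psi)$. The positive function $h(s)=s/(1-e^{-s})$ satisfies $h(s)-h(-s)=s$ and $h(s)=e^sh(-s)$. Put
$$\rho=Vh(\psi),\qquad w=\G\rho,\qquad K=\rho e^{-w}.$$
Then $w(x)-w(-x)=\psi(x)$, and $K$ is even, bounded and compactly supported. The normal solutions $w(x)$ and $w(-x)$ are distinct and agree at the origin.

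\emph{Normality.} Let $n\geq3$ and $c>0$. Let $v_c$ be the normal solution for $g_{1+2c}$ with $v_c(0)=0$. The functions $v_c-c|x|^2$ are distinct, vanish at the origin, and solve \eqref{eq:L} with $K=g_1$. For odd $n$, the operator is read here as $(-\Delta)^{1/2}(-\Delta)^{(n-1)/2}$.

\appendix
\section{Some Technical Facts}

\begin{lem}\label{lem:grad}
Let $1<q<\infty$, $R>0$ and $D_\tau=A_\tau\cap B_R$. There is a constant $C$, independent of $\eps$, such that every $f$ vanishing outside $B_R$ satisfies
$$\|\nabla W_\eps*f\|_{L^q(B_R)}\leq C\|f\|_q,\qquad\int_0^\infty\diam(D_\tau)\int_{D_\tau}|\nabla W_\eps*f|\,dx\,d\tau\leq C\|f\|_p .$$
\end{lem}

\begin{proof}
Let $n=1$. We have
$$g_\eps(x)-g_{1/\eps}(x)=\int_0^\infty\one_{\{\sqrt\eps\,r<|x|<r/\sqrt\eps\}}\,re^{-r^2/2}\,dr.$$
So by \eqref{eq:gradW}, $-W_\eps'$ is an average of truncated Hilbert kernels, and these act uniformly boundedly on $L^q(\R)$. The second bound follows from the first, because $\int_0^\infty\diam(D_\tau)\,d\tau=\int_{B_R}K$.

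Let $n\geq2$. The first bound follows from $|\nabla W_\eps|\leq1/(\gamma|x|)\in L^1_\loc$. For the second, let $D\subset B_R$ be convex, with volume $v>0$ and diameter $\ell$. A hyperplane section of $D$ orthogonal to a diameter has measure at most $nv/\ell$, since $\overline D$ contains the double cone over it. Hence, for $0<\theta<1-1/p$ and any $y$,
$$|D\cap(y+B_r)|\leq C\min\{r^n,rv/\ell\}\leq Cr^{1+(n-1)\theta}(v/\ell)^{1-\theta}.$$
We use this for $r<\ell$, and the bound $v$ for $r\geq\ell$. This gives
$$\ell\int_D\frac{dx}{|x-y|}=\ell\int_0^\infty|D\cap(y+B_r)|\,\frac{dr}{r^2}\leq C\ell^{n\theta}v^{1-\theta}+v\leq Cv^{1-\theta}.$$
Finally, $|D_\tau|\leq C\min\{1,\tau^{-p}\}$ and $(1-\theta)p>1$. So the integral in question is at most $C\|f\|_1\leq C\|f\|_p$.
\end{proof}

\begin{lem}\label{lem:split}
Let $\rho\in\CC\cap L^1$ with $\int_{B_2}\rho>0$. Then there are $r\geq2$ and a nonzero $\rho_1\in\CC$, vanishing outside $B_r$, such that $\rho-\rho_1\in\CC$.
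\end{lem}

\begin{proof}
By the layer cake formula, $\rho$ is the limit in $L^1_\loc$ of finite positive combinations $u_k$ of indicators of origin-symmetric convex sets. Fix $r\geq2$, and let $u_k'$ be the part of $u_k$ coming from sets contained in $B_r$. Since $0\leq u_k'\leq u_k$, these functions are uniformly integrable. So a subsequence converges weakly in $L^1(B_r)$ to some $\rho_1$. The cone $\CC$ is weakly closed, and hence contains $\rho_1$ and $\rho-\rho_1$.

An origin-symmetric convex set $A\not\subset B_r$ contains a point $y$ with $|y|=r$. Then $A\cap B_r$ contains the disjoint sets $\frac12(A\cap B_2)+\frac{2j}ry$ for the integers $0\leq j\leq r/4$. Thus $|A\cap B_2|\leq2^{n+2}r^{-1}|A\cap B_r|$. It follows that $\int_{B_2}(\rho-\rho_1)\leq2^{n+2}r^{-1}\int\rho$, so $\rho_1\neq0$ if $r$ is large.
\end{proof}

\end{document}
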